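\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathbf{SL}(2,\R)}
\newcommand{\SLt}{\widetilde{\mathbf{SL}}(2,\R)}
\newcommand{\tM}{\tilde M}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\vv}{\mathfrak v}
\newcommand{\tor}{\mathfrak t}
\newcommand{\s}{\mathfrak s}
\newcommand{\n}{\mathfrak n}
\newcommand{\sld}{\mathfrak{sl}_2}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ad}{\operatorname{ad}}

\title{Conservative flows preserving a rigid geometric structure in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
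\maketitle

\begin{abstract}
We classify the volume-preserving flows of compact three-manifolds which preserve an analytic rigid geometric structure, whatever its type and order. The list contains non-algebraic flows, obtained from geodesic flows by time changes built from holomorphic automorphic forms.
\end{abstract}

\section{Introduction}

A rigid geometric structure on a compact manifold seldom has a non-compact group of automorphisms. The vague general conjecture of D'Ambra and Gromov \cite{DG} predicts that the exceptions can essentially be listed.

In dimension three, this has been confirmed for one geometry at a time. Ghys \cite{Gh} treated Anosov flows with smooth invariant distributions. Zeghib \cite{Z} classified the flows preserving a Lorentzian metric, and Frances \cite{Fr} the Lorentzian manifolds with a non-compact isometry group. Falbel, Mion-Mouton and Veloso \cite{FMV} gave a direct treatment of strict path structures. All these structures preserve a volume, and each proof depends on a connection specific to the geometry at hand.

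In this paper no geometry is fixed. We settle the conjecture for volume-preserving flows in dimension three, for all analytic rigid structures at once and without any dynamical hypothesis.

\subsection{Flows preserving a rigid structure}

Geometric structures will always be of algebraic type, in the sense of Gromov \cite{Gr}. Two families of flows, defined precisely in section \ref{s:models}, enter the statement. A \emph{twist flow} translates each orbit of a local action of $S^1$ or $\mathbb T^2$, at a speed depending on the orbit. An \emph{Eichler time change} of a geodesic or horocycle flow is obtained by dividing its generator by a function cohomologous to
\[
c+\re(F_1+\dots+F_k),
\]
where $c$ is a constant and the $F_j$ are holomorphic automorphic forms.

\begin{thm}\label{thm:main}
Let $X$ be a non-zero analytic vector field on a compact connected three-manifold, preserving an analytic volume form and an analytic rigid geometric structure. Then, up to a finite covering, its flow is analytically conjugate to:
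\begin{enumerate}
\item a twist flow;
\item or the flow of a left-invariant vector field on a compact quotient of $\R^3$ or $\mathbf{Heis}(3)$;
\item or a constant-time suspension of a hyperbolic automorphism of $\mathbb T^2$;
\item or an Eichler time change of the geodesic or horocycle flow of $\Gamma\backslash\SLt$, for a cocompact lattice $\Gamma$.
\end{enumerate}
Conversely, each of these flows preserves an analytic volume and an analytic rigid geometric structure.
\end{thm}

\begin{cor}\label{cor:top}
If an analytic rigid structure containing a volume form on a compact connected three-manifold $M$ has a non-zero global Killing field, then a finite cover of $M$ is a torus bundle or carries a non-trivial circle action. In particular $M$ is not hyperbolic. Conversely, orientable torus bundles and orientable manifolds with such a circle action all carry a structure of this kind which is invariant under a non-equicontinuous flow.
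\end{cor}

\subsection{Anosov flows}

For chaotic flows, analyticity can be dropped.

\begin{thm}\label{thm:smooth}
Let a $C^\infty$ flow of a compact connected three-manifold preserve a $C^\infty$ rigid geometric structure, and a $C^\infty$ volume which is ergodic and has positive entropy. Then the structure is locally homogeneous everywhere, and the flow is Anosov. Up to a finite covering, it is $C^\infty$-conjugate to a suspension as above or to an Eichler time change of a geodesic flow.
\end{thm}

A contact Anosov flow with smooth invariant distributions satisfies these hypotheses, since it preserves a strict path structure. The flows found by Ghys in that case are the Eichler time changes involving only forms of weight two. With a form of higher weight, the flow still preserves a rigid structure, but $E^s\oplus E^u$ is no longer smooth (Proposition \ref{prop:new}). So a conservative Anosov flow preserving a rigid structure need not be algebraic, even in the extended sense of \cite{Gh}.

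\subsection{Relations to other works}

The proof studies the geometry induced by the local Killing fields on the space of orbits. Two difficulties appear. First, an open dense orbit of Killing fields may have a non-empty complement, as in the examples of \cite{DGu}; the volume is used to control this. Second, the fundamental group does not act properly on the space of orbits, so that Carri\`ere's completeness argument by degenerating ellipsoids \cite{Ca} does not apply. We keep his ellipsoids, but use continuous families of them to sweep out large convex sets.

Some of the transverse geometries that we meet have been studied for their own sake: see \cite{BMT} for Lorentzian flows, and Matsumoto's memoir \cite{Ma} for affine flows. The latter is close to our Proposition \ref{prop:affine}, which we prove independently. The integrals of $\re F_j$ along closed geodesics are known as Margulis invariants \cite{La,GLM}. To our knowledge, it had not been observed that the corresponding time changes preserve rigid structures.

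Unlike \cite{Fr,FMV}, we do not treat discrete automorphism groups. This case, and that of smooth flows outside Theorem \ref{thm:smooth}, remain open for general rigid structures.

\subsection*{Organization of the paper}

Section \ref{s:models} describes the models and proves the converse part of Theorem \ref{thm:main}. Section \ref{s:transverse} introduces the transverse geometry and reduces the problem to locally homogeneous structures. Section \ref{s:proof} proves completeness and the two theorems. A criterion for a flow to be a twist flow is proved in the appendix.

\section{Rigid flows in dimension 3}\label{s:models}

Throughout, $M$ is a compact connected orientable three-manifold with universal cover $\tM$ and fundamental group $\Gamma$, and $(\varphi^t)$ is the flow of $X$.

\begin{dfn}
A \emph{geometric structure} of order $r$ is a map from the bundle of $r$-frames of $M$ to a smooth real algebraic variety, equivariant for an algebraic action of the group of $r$-jets of diffeomorphisms of $(\R^3,0)$. It is \emph{rigid} if, for large $k$ and at every point, a $(k+1)$-jet of diffeomorphism preserving the corresponding jet of the structure is determined by its $k$-jet.
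\end{dfn}

A rigid structure remains rigid when another structure is added to it. All our examples come from the following criterion.

\begin{lemma}\label{lem:criterion}
Let $\mathcal W$ be a finite-dimensional space of analytic sections of $S^2\mathrm T\tM$, invariant under $\Gamma$ and $(\varphi^t)$. If at each point some element of $\mathcal W$ is positive definite, then $X$ preserves an analytic rigid structure.
\end{lemma}

\begin{proof}
By analyticity and compactness, there is a $k$ such that the $k$-jet at any point is injective on $\mathcal W$. The field of subspaces $j^{k+1}_z\mathcal W$ is then an invariant structure on $M$, with values in a Grassmannian. A $(k+2)$-jet of diffeomorphism with trivial $(k+1)$-jet acts trivially on $k$-jets of tensors. If it preserves $j_z^{k+1}\mathcal W$, it therefore fixes this space pointwise. Thus it fixes the $(k+1)$-jet of a Riemannian metric, and is trivial. The same argument applies at higher orders.
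\end{proof}

In particular, it suffices that $X$ commute with a transitive finite-dimensional Lie algebra of analytic vector fields on $\tM$ normalized by $\Gamma$: take for $\mathcal W$ the span of their symmetric products. This covers cases 2 and 3 of Theorem \ref{thm:main}, using right-invariant fields in the first and constant fields of $\R^3$ in the second.

\subsection{Twist flows}

\begin{dfn}
The flow of $X$ is a \emph{twist flow} if there is an abelian Lie algebra $\tor$ of complete analytic vector fields on $\tM$, of dimension $k\in\{1,2\}$ and with generic orbits of dimension $k$, such that $\Gamma$ normalizes $\tor$, $\exp\Lambda\subset\Gamma$ for some lattice $\Lambda\subset\tor$, and $X$ commutes with $\tor$ and is tangent to its orbits.
\end{dfn}

Averaging over $\tor/\Lambda$ gives an analytic metric $q\in S^2\mathrm T\tM$ invariant under $\tor$ and $\Gamma$. On a dense open set $X=\sum h_iZ_i$, where $(Z_i)$ is a basis of $\tor$ and the $h_i$ are $\tor$-invariant. In a $\tor$-invariant frame, $\mathrm D\varphi^t=\mathrm{id}+t\sum Z_i\otimes dh_i$. Hence the flow preserves the volume of $q$, and $\varphi^t_*q$ is a polynomial in $t$ of degree at most two. Lemma \ref{lem:criterion} applies to the span of its coefficients. The flow is not equicontinuous unless the $h_i$ are constant.

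If $k=1$, a cover of $M$ of degree at most two has a circle action. If $k=2$, the orbit space of $\tor$ in $M$ is a circle or a segment, and a finite cover of $M$ is a torus bundle or has an action of $\mathbb T^2$. Conversely, torus bundles and manifolds with a circle action carry twist flows with non-constant $h_i$. So Corollary \ref{cor:top} follows from Theorem \ref{thm:main}.

\subsection{Eichler time changes}\label{ss:eichler}

Let $\Gamma$ be a cocompact lattice of $\SLt$ and $(E,F,H)$ the usual basis of $\sld$. Let $w$ be one of the left-invariant fields $H$ or $E$, which generate the geodesic and horocycle flows. A \emph{holomorphic form of weight $m$} is a $\Gamma$-invariant function $g\mapsto f(g\cdot i)(g_{21}i+g_{22})^{-m}$, where $f$ is holomorphic on the upper half-plane and $(g_{ij})$ is the image of $g$ in $\SL$.

\begin{dfn}
An \emph{Eichler time change} of $w$ is a vector field $w/\tau$ on $\Gamma\backslash\SLt$, where $\tau$ is a nowhere vanishing function of the form
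\begin{equation}\label{eq:tau}
\tau=c+\re(F_1+\dots+F_k)+w\cdot h .
\end{equation}
Here $c\in\R$, $h$ is analytic, and the $F_j$ are holomorphic forms of integer weights $2\le m_1<\dots<m_k$, which are even if $w=H$.
\end{dfn}

Put $\Sigma=\SLt/\exp(\R w)$, with base point $o$. For $c\in\R$, let $N_c\to\Sigma$ be the $\SLt$-equivariant principal $\R$-bundle such that $\exp(sw)n_0=\varphi^{cs}(n_0)$. Here $n_0$ lies above $o$ and $(\varphi^t)$ is the principal action, with generator $X$. Let $\vv$ be a finite-dimensional invariant space of functions on $\Sigma$ containing the constants. It acts on $N_c$ by translations in the fibres, and $\vv\rtimes\SLt$ is transitive and commutes with $X$. A cocycle $p\colon\Gamma\to\vv$ defines an action $\gamma\mapsto p_\gamma\circ\gamma$ of $\Gamma$ on $N_c$.

\begin{lemma}\label{lem:eichler}
If this action is proper and cocompact, then $(\Gamma\backslash N_c,X)$ is analytically conjugate to an Eichler time change of $w$. Every Eichler time change is obtained in this way, and therefore preserves an analytic volume and an analytic rigid structure.
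\end{lemma}

\begin{proof}
Let $u\colon\SLt\to\vv$ satisfy $u(\gamma g)=p_\gamma+\gamma\cdot u(g)$. The map $\Psi(g)=u(g)\,g\,n_0$ is $\Gamma$-equivariant and covers the identity of $\Sigma$. We have
\[
\Psi_*w=\tau X,\qquad \tau(g)=c+du_g(w)(g\cdot o).
\]
The space $\vv$ is a sum of modules $V_m=\mathrm{Sym}^{m-2}\R^2$. A given $V_m$ embeds in the functions on $\Sigma$ exactly when it has a non-zero $w$-invariant linear form $v$, the evaluation at $o$. This holds for all $m$ if $w=E$, and for even $m$ if $w=H$.

Every class of $H^1(\Gamma,V_m)$ comes from the image of $\Gamma$ in $\SL$. Indeed a cocycle maps the central kernel into $V_m^\Gamma$, and this kernel has finite image in $H_1(\Gamma,\Z)$. By the Eichler--Shimura isomorphism \cite[Chapter 8]{Sh}, these classes are exactly those of the forms
\[
\re\bigl(F(g)\,\zeta\otimes g\cdot e\bigr).
\]
Here $F$ is a holomorphic form of weight $m$, $\zeta$ is the left-invariant form equal to $d(g\cdot i)$ at the identity, and $e=(e_1-ie_2)^{m-2}$. Since $\zeta(w)v(e)\ne0$, choosing $du$ to be a sum of such forms gives exactly the functions \eqref{eq:tau} with $h=0$. Adding $h$ to the constant component of $u$ adds $w\cdot h$ to $\tau$.

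If $\tau$ does not vanish, $\Psi$ is a diffeomorphism. With Lemma \ref{lem:criterion} this proves the second claim, the invariant volume being $\tau$ times the Haar volume. If the action is proper and cocompact, then $\Psi$ is proper, so $|\int_0^T\tau(g\exp(sw))ds|\to\infty$ uniformly in $g$. Replace $u$ by its average along $w$ over a large time $T$. This replaces $\tau$ by its average, which is cohomologous to $\tau$ and does not vanish.
\end{proof}

\begin{prop}\label{prop:new}
If $w=H$, $m_k\geq4$ and $F_k\neq0$, then the distribution $E^s\oplus E^u$ of the Anosov field $w/\tau$ is not $C^\infty$.
\end{prop}

\begin{proof}
Otherwise there is a smooth invariant one-form $\theta$ with $\theta(w)=\tau$. By ergodicity, $d\theta$ is a constant multiple of the differential of the standard contact form. So $\tau$ is cohomologous to a constant plus the real part of a form of weight two. We obtain a smooth coboundary with finitely many Fourier modes in the fibres, the highest being $F_k/2$. By \cite{GK}, its primitive has only lower modes. Then $F_k$ is in the image of the raising operator, which is orthogonal to holomorphic forms. Hence $F_k=0$.
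\end{proof}

\section{The transverse geometry of a rigid flow}\label{s:transverse}

We now assume the hypotheses of Theorem \ref{thm:main}, and include $X$ and the volume form $\mu$ in the structure. We write $\omega=i_X\mu$.

\subsection{Preliminaries on Killing fields}

We use the following results of Gromov on compact analytic manifolds \cite{Gr} (see also \cite{Be,An}).
\begin{itemize}
\item[(G1)] Local Killing fields extend to $\tM$, where they form a finite-dimensional Lie algebra $\g$ on which $\Gamma$ acts.
\item[(G2)] The germs of automorphisms fixing a point form a real algebraic group, through their jets of any sufficiently large order.
\item[(G3)] On a dense subanalytic open union of Killing orbits, these orbits are the components of the fibres of a subanalytic map of constant rank, given by rational invariants of the jets of the structure.
\end{itemize}
The field $X$ is central in $\g$. Each $Y\in\g$ has a \emph{Hamiltonian}, an analytic first integral $J$ on $\tM$ with $dJ=i_Y\omega$. We fix smooth $\Gamma$-equivariant Euclidean norms $\|\cdot\|_z$ on $\g$, for $z\in\tM$. By compactness,
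\begin{equation}\label{eq:norm}
|Y(z)|\le C\|Y\|_z,\qquad \|Y\|_{z'}\le e^{Cd(z,z')}\|Y\|_z .
\end{equation}

Let $f$ be an analytic first integral. \emph{If the time-one map of $fX$ is a local automorphism, then $fX$ is a Killing field.} To see this, subtract a constant so that $f$ vanishes at a point. The jets of the flow of $fX$ there form a unipotent one-parameter group, in which the integer times are Zariski dense.

Among all finite covers of $M$, and all invariant analytic rigid structures on them containing $X$ and $\mu$, \emph{we choose one for which $\dim\g$ is minimal}. This property persists in further finite covers. The second part of the next lemma is the argument behind Gromov's representation theorem (compare \cite{An}).

\begin{lemma}\label{lem:min}
\begin{enumerate}
\item If $\g$ has an open orbit, every analytic first integral on $M$ is constant.
\item Every $\Gamma$-invariant subspace $\mathfrak a\subset\g$ is an ideal. If $\Gamma$ acts on $\g/\mathfrak a$ through a virtually nilpotent group, then $\g/\mathfrak a$ is nilpotent.
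\end{enumerate}
\end{lemma}

\begin{proof}
By minimality, $\g$ preserves every analytic structure invariant under the flow. This gives the first claim. Let $\mathcal Z$ be the Zariski closure of the image of $\Gamma$ in $\mathrm{Aut}(\g)$. For large $k$, a $(k+1)$-frame of $\tM$ defines an injection of $\g$ into the $k$-jets of vector fields at $0\in\R^3$. Its class modulo $\mathcal Z$ lies in an algebraic homogeneous space, and defines a flow-invariant structure on $M$. Since $Y\in\g$ preserves it, $\exp(t\ad Y)\in\mathcal Z$. The second claim follows.
\end{proof}

The following criterion is proved in the appendix.

\begin{prop}\label{prop:twist}
Let $I\colon M_0\to\R^n$ be a first integral on a dense invariant subanalytic open set, which is analytic, subanalytic and of locally constant non-zero rank. Assume that each component of a fibre is an orbit of $X$, or an orbit of the Killing fields preserving $I$. Then $X$ generates a twist flow.
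\end{prop}

By (G3), this settles the case where $\g$ has no open orbit. \emph{We assume from now on that it has one.}

\subsection{Transverse models}\label{ss:models}

The algebra $\g$ is transitive outside a proper analytic subset of $M$. Let $U$ be a component of the complement. Being central, $X$ does not vanish on $U$. The fields of $\g$ collinear with $X$ form an abelian ideal $\vv$, which we view as a space of first integrals. The quotient $\bb=\g/\vv$ acts transitively on local transversals and preserves the area form $\omega$. By Lie's classification \cite{GKO,BBH}, $\bb$ and its simply connected model $\Sigma$ are among the following.
\begin{itemize}
\item[(a)] The isometry algebra of the sphere, the Euclidean plane or the hyperbolic plane.
\item[(b)] $\sld$ acting on $\SLt/\exp(\R w)$, with $w=H$ or $E$. For $w=E$, this is the universal cover of $\R^2\setminus\{0\}$.
\item[(c)] $\sld\ltimes\R^2$ acting on $\R^2$.
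\item[(d)] $\langle\partial_x,\ x\partial_x-y\partial_y,\ \partial_y,\ x\partial_y,\dots,x^r\partial_y\rangle$ acting on $\R^2$, with $r\ge0$.
\item[(e)] $\R\partial_x\ltimes\mathcal F\partial_y$ acting on $\R^2$, where $\mathcal F\neq0$ is a finite-dimensional translation-invariant space of functions of $x$.
\end{itemize}

By \cite{Mo}, $\g$ also has a simply connected homogeneous model $N$ of dimension three, and there is a developing map $\tilde U\to N$. Let $G$ and $B$ be the connected transformation groups of $N$ and $\Sigma$ generated by $\g$ and $\bb$. By (G2), the holonomy of a finite cover of $U$ lies in $G$. Unless $\Sigma$ is the sphere, it is contractible. Then $N=\Sigma\times\R$ with $X=\partial_t$, and the kernel of $G\to B$ is $\exp\vv$, by the remark following \eqref{eq:norm}.

\begin{lemma}\label{lem:bounded}
Let $V$ be a smooth vector field on a finite cover of $U$. Suppose that at each point $z$, $V(z)=Y(z)$ for some $Y\in\g$ with $\|Y\|_z\le C$. Then $V$ is complete.
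\end{lemma}

\begin{proof}
For a basis $(Y_i)$ of $\g$, put $m=\sum\mu(Y_i,Y_j,Y_k)^2$ on $\tM$. In finite time a trajectory stays in a compact set of $\tM$. There $|V\cdot m|\le C'm$, because $\g$ preserves $\mu$. So the trajectory stays away from $\{m=0\}$.
\end{proof}

\begin{lemma}\label{lem:e}
Assume that $\bb$ has type {\rm(e)}, and let $\Delta$ be the fundamental group of a finite cover of $U$ with holonomy in $G$. Then $x\colon\tilde U\to\R$ is a trivial fibration. Moreover $\Delta$ is virtually nilpotent, or the leaves of $dx$ are compact and its periods form a discrete group.
\end{lemma}

\begin{proof}
The linear form $\ell(Y)=dx(Y)$ on $\g$ is $\Delta$-invariant. The subanalytic set $U$ has finite inner diameter, so $\|\ell\|_z$ is bounded below by \eqref{eq:norm}. Evaluate at each $z$ the element of $\ell^{-1}(1)$ of least norm. By Lemma \ref{lem:bounded} this gives a complete field $V$ with $dx(V)=1$, whence the first claim.

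The kernel $K\subset\Delta$ of the periods acts freely and properly on a leaf. Since $X$ is complete, this leaf is the product of an interval by $\R$, and $K$ acts by maps $(y,t)\mapsto(y+c,t+p(y))$. So $K$ is a solvable fundamental group of an orientable surface, hence free abelian of rank at most two. If the rank is two, we get the second alternative. Otherwise $\Delta$ is virtually nilpotent, as $\Delta/K$ is abelian.
\end{proof}

\subsection{Local homogeneity}

\begin{prop}\label{prop:homog}
Either $U=M$, or $X$ generates a twist flow.
\end{prop}

\begin{proof}
The algebra $\g$ is transitive wherever one of the functions $\omega(Y,Y')$, with $Y,Y'\in\g$, is non-zero. If $\bb$ contains the translations of $\R^2$, one of these functions is a non-zero constant. For the sphere, the hyperbolic plane and type (b) with $w=H$, they are the linear coordinates on a non-degenerate quadric, so a quadratic form in them is a non-zero constant. The same holds in type (e) if $\mathcal F$ contains $\cos\kappa x$ and $\sin\kappa x$ for some $\kappa\in\R$. In all these cases $U=M$, by analytic continuation. Two cases remain.

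\emph{Type {\rm(b)} with $w=E$.} Let $\s$ be a Levi factor of $\g$. If it is transitive somewhere, then $\mu$ is constant on a basis of $\s$, since $\s$ is unimodular, and $U=M$. We show that the other possibility does not occur.

Suppose that the orbits of $\s$ are surfaces. We can choose $t$ constant on them, and $\mu=\omega\wedge dt$. The finite-dimensional module $\vv$ consists of polynomials on $\R^2$. Let $(q_j)$ be a basis of $[\s,\vv]$, with $q_j$ homogeneous of degree $k_j$. The Levi factors form an affine space modelled on $[\s,\vv]$, so there is a smooth $\Gamma$-equivariant choice $z\mapsto\s_z$ on all of $\tM$. For $z$ above $U$, the orbits of $\s_z$ are the levels of $t+\sum u_j(z)q_j$. Let $R(z)$ be the lift of the radial field of $\R^2$ tangent to the orbit of $\s_z$ through $z$, and put $\lambda=\frac12 i_R\omega$. Then $d\lambda=\omega$ and $dq_j\wedge\lambda=\frac{k_j}{2}q_j\omega$. Therefore
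\[
\beta=\lambda\wedge\Bigl(dt+\sum u_j\,dq_j\Bigr)-\sum\frac{k_j}{k_j+2}\,q_j\,du_j\wedge\lambda
\]
satisfies $d\beta=\mu$. We have $\beta=i_V\mu$, where
\[
2V=R-\sum\frac{k_j}{k_j+2}\bigl(du_j(R)\,q_jX-du_j(q_jX)\,R\bigr).
\]
This field descends to $U$, because $\sum du_j\otimes q_j$ is the differential of $z\mapsto\s_z$ and the grading of $\vv$ is canonical. The vector $R(z)$ is the value of an element of $\s_z$ acting on $\R^2$ with eigenvalues $\pm1$ and one prescribed eigenline. By compactness of $M$, this element can be chosen of bounded norm. So $V$ is complete by Lemma \ref{lem:bounded}. But it has divergence $1$ and $U$ has finite volume, a contradiction.

\emph{Type {\rm(e)}, all exponents of $\mathcal F$ having non-zero real part.} Suppose $U\ne M$. We claim that a finite index subgroup of $\Delta$ fixes a non-constant Hamiltonian $J$. If $dx$ has no periods, take a primitive of a non-zero element of $\mathcal F$. Otherwise, $U$ being non-compact, Lemma \ref{lem:e} allows us to assume $\Delta$ nilpotent. Take $\gamma\in\Delta$ acting by $(x+c,y+f(x))$ with $c\ne0$. The operator $f\mapsto f(\cdot+c)-f$ is invertible on $\mathcal F$. So a conjugation makes $f=0$, and iterated commutators with $\gamma$ show that $f=0$ for every element of $\Delta$. Then $J=y$ is fixed.

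The elementary symmetric functions of the finitely many translates of $J$ define a subanalytic first integral $I$ on $U$. Where its rank is maximal, the components of its fibres are orbits of $X$, or regular levels of $J$. The latter are orbits of $X$ and of a Killing field with Hamiltonian $J$. If $U\ne M$, this applies to every component $U$, and Proposition \ref{prop:twist} concludes.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:smooth}}\label{s:proof}

We may now assume that $U=M$ and that the holonomy of $\Gamma$ lies in $G$. In type (a), $\tM\to\Sigma$ is a Riemannian submersion for a $\Gamma$-invariant metric, hence a fibration. If $\Sigma$ were the sphere, $\tM$ would be compact or equal to $S^2\times\R$. Then $\Gamma$ would be virtually cyclic, contrary to Lemma \ref{lem:min}. So $N=\Sigma\times\R$.

\subsection{The space of orbits}

Let $S\subset\tM$ be the preimage of $\Sigma\times\{0\}$. Since $X$ is complete, $\tM=S\times\R$. The space of orbits $S$ is thus a simply connected \emph{Hausdorff} surface, with an equivariant local diffeomorphism $D\colon S\to\Sigma$. In particular $M$ is aspherical. We write $\rho\colon\Gamma\to B$ for the holonomy of $D$.

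\begin{lemma}\label{lem:dichotomy}
The group $\Gamma$ acts faithfully on $S$. Moreover, either a non-zero ideal of $\bb$ consists of complete vector fields on $S$, or the following holds.
\begin{itemize}
\item[{\rm(P)}] If the $\gamma_n\in\Gamma$ are distinct and $\gamma_nK\cap K\neq\emptyset$ for a compact set $K\subset S$, then $\rho(\gamma_n)\to\infty$ in $B$.
\end{itemize}
\end{lemma}

\begin{proof}
An element $\gamma\neq1$ acting trivially on $S$ has the form $z\mapsto\varphi^{h(z)}(z)$, with $h$ analytic and nowhere zero. All orbits in $M$ are then closed. Averaging analytic functions over them gives non-constant analytic first integrals, contrary to Lemma \ref{lem:min}.

Let $\hat S$ be the pull-back of $B\to\Sigma$ by $D$. The automorphisms of its Maurer--Cartan parallelism form a Lie group acting properly, whose Lie algebra consists of complete fields of $\bb$. If $\Gamma$ is discrete in this group, (P) holds. Otherwise the Lie algebra of its closure is non-zero and $\Gamma$-invariant, hence an ideal.
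\end{proof}

We say that a subset of $\Sigma$ \emph{lifts at} $s\in S$ if $D$ has a continuous section over it passing through $s$. Two sections over a connected set which agree at one point are equal.

In types (b) and (d) the isotropy of $B$ is contractible. So there is a smooth equivariant map $g\colon\tM\to B$ with $g(s,t)\cdot o=D(s)$. By compactness of $M$, there is a neighbourhood $Q$ of $o$ such that each \emph{box} $g(s,t)Q$ lifts at $s$. In type (c), a metric on $\mathrm TM/\R X$ with area form $\omega$ gives in the same way a continuous equivariant family of ellipses $\E(s,t)$. They have constant area, are centred at $D(s)$, and lift at $s$.

Under (P), $g(s,t)$ tends to infinity as $|t|\to\infty$, uniformly for $s$ in compact sets, and so does the length of $\E(s,t)$. This follows by writing $(s,t)=\gamma z$ with $z$ in a compact fundamental set.

\subsection{Completeness of the transverse structure}

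\begin{prop}\label{prop:easy}
In types {\rm(a)}, {\rm(b)} and {\rm(e)}, $D$ is a diffeomorphism.
\end{prop}

\begin{proof}
Type (a) was treated above. In type (e), the field $\partial_y$ on $S$ is $\Gamma$-invariant. It comes from a vector field of $M$, so it is complete, and Lemma \ref{lem:e} concludes.

In type (b) with $w=E$, the radial field is complete for the same reason. So $D$ identifies $S$ with the part of $\Sigma$ above an interval of angles. An endpoint would give a $\Gamma$-invariant Borel subalgebra of $\sld$, which Lemma \ref{lem:min} forbids.

For $w=H$ we may assume (P), since otherwise all of $\bb$ is complete. Write $g(\varphi^tz)=g(z)\exp(a(z,t)H)$. The cocycle $a$ is defined on $M$, and $|a|\to\infty$ uniformly with $|t|$. By connectedness it has a constant sign for large $t$, and then the opposite sign for large $-t$. The boxes therefore contain arbitrarily long arcs of the curves $u\mapsto g(z)\exp(uE)o$ and $u\mapsto g(z)\exp(uF)o$. The fields $E,F,H$ of $\hat S$ are thus complete, and $\hat S\to B$ is a covering.
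\end{proof}

For type (c) we need a way of lifting large convex sets.

\begin{lemma}\label{lem:sweep}
Let $\sigma,m\colon[0,1]\to\R$ be continuous, with $0=\sigma(0)\le\sigma\le\sigma(1)$. Suppose that $[0,\sigma(1)]\times\{0\}$ is lifted to $S$, and that each segment
\[
\{(\sigma(u)+m(u)y,\,y):|y|\le L\}
\]
lifts at the corresponding point. Then the convex set
\[
C=\{(x,y):|y|\le L,\ m(0)y\le x\le\sigma(1)+m(1)y\}
\]
has a lift extending that of the base.
\end{lemma}

\begin{proof}
By the intermediate value theorem, each point of $C$ lies on one of the segments. By convexity, the part of this segment joining it to the base lies in $C$. A lift of $C\cap\{|y|<h\}$ agrees with the lifts of these parts, so it extends to the compact set $C\cap\{|y|\le h\}$, and then slightly beyond. The same extension is possible from $h=0$.
\end{proof}

\begin{prop}\label{prop:affine}
In type {\rm(c)}, $D$ is a diffeomorphism.
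\end{prop}

\begin{proof}
Suppose not. Every non-zero ideal of $\bb$ contains the translations, so (P) holds. Let $\C(s)\subset S^1$ be the set of directions of the rays from $D(s)$ which lift at $s$. Then $\C(s)\ne S^1$ for all $s$. We call \emph{needle} the major axis of $\E(s,t)$. For $s$ in a compact set and large $t$, it varies continuously and is as long as we wish.

\emph{Step 1: the Lyapunov exponents vanish almost everywhere.} At a regular point $s$ with non-zero exponents, the stable line lifts entirely, and the needles converge to it as $t\to+\infty$. The orbit of any other point of this line is forward asymptotic to the orbit $s$, so its needles have the same limit. Thus two stable lines which meet in $S$ are equal.

Suppose that these regular points have a density point. The largest open round disc centred there which lifts has a boundary point $p$ to which the lift does not extend. Long needles centred in this disc never point towards $p$. By Fubini's theorem, almost every such regular point $s$ of the disc lies between two others $s_\pm$, on a line through $p$. Apply Lemma \ref{lem:sweep} to the needles at time $t$ along $[s,s_\pm]$, and let $t\to+\infty$. If the stable lines of $s$ and $s_\pm$ were not parallel, they would meet in $S$. So they are parallel, and a strip around the stable line of $s$ lifts.

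The width of the largest such strip, measured with the ellipse $\E(s,t)$, is a measurable function on $M$ which tends to infinity along the orbit. By Poincar\'e recurrence it is infinite. Then $\C(s)=S^1$, a contradiction.

\emph{Step 2: there is exactly one measurable equivariant line field $\xi$, and almost everywhere it is a limit of needle directions.} Suppose that two equivariant line fields differ on a set of positive measure. By Step 1 and Atkinson's theorem \cite{At}, some orbit returns at arbitrarily large times to a set where their angle is bounded below, with expansion close to $1$ along the first. As area is preserved, the ellipses are bounded at these times, contrary to (P).

The set of limit directions of the needles at $s$, as $t\to+\infty$, is closed, connected and equivariant in $\R P^1$. By the above it is almost never a proper non-trivial arc. If it is a point, call it $\xi(s)$. If it is $\R P^1$, then exactly one line through $D(s)$ fails to lift, since two would confine the needles to an arc. We call this line $\xi(s)$.

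It follows that any finite set of directions defined measurably and equivariantly is almost everywhere contained in $\xi$: use the cyclic order to number its elements starting from $\xi$. Moreover $\xi$ is not almost everywhere constant, by Lemma \ref{lem:min}.

\emph{Step 3: half-planes.} Choose typical points $s,s'$ in a small disc, such that $\xi(s)$, $\xi(s')$ and the direction of $[s,s']$ are all distinct. Choose $t_n,t'_n\to+\infty$ realizing these two limits. Follow the needles along the straight path from $(s,t_n)$ to $(s',t_n')$. Stop when their slope $m$, relative to the base $[s,s']$, first differs from its initial value by a small fixed $\delta$.

By Lemma \ref{lem:sweep}, in the limit $\C(s)$ contains an open arc adjacent to $\xi(s)$, on the side of $s'$. There are at most four maximal arcs adjacent to $\xi(s)$, so their other endpoints lie in $\xi(s)$ by Step 2. Hence the open half-plane bounded by the line $\xi(s)$ and containing $s'$ lifts at $s$. The same holds with $s$ and $s'$ exchanged. The open set $\Omega\subset S$ of points lying in two non-parallel lifted half-planes therefore contains the midpoint of $[s,s']$.

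\emph{Step 4: conclusion.} For $s\in\Omega$, the interior of $\C(s)$ has a unique component of length greater than $\pi$. For almost every such $s$, Step 2 shows that this component is the complement of one direction. So the complement of a closed ray, with origin $p$, lifts at $s$, and the lift does not extend to $p$.

This lifted slit plane lies in $\Omega$, and the segment from any of its points to $p$ fails to lift. The slit plane of almost any of its points thus has the same origin $p$, its slit being opposite to that point. Turning around $p$ in both directions, we obtain a map from the universal cover of $\R^2\setminus\{p\}$ to $S$, compatible with $D$. Its image is open. It is closed, because no lift extends to $p$. Hence $D(S)=\R^2\setminus\{p\}$ and $\rho(\Gamma)$ fixes $p$, contrary to Lemma \ref{lem:min}.
\end{proof}

In the last type, a weaker statement will suffice.

\begin{prop}\label{prop:d}
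In type {\rm(d)}, $\Gamma$ is polycyclic.
\end{prop}

\begin{proof}
The group $B$ consists of the maps $(x,y)\mapsto(ax+b,\,y/a+q(x))$, with $a>0$ and $\deg q\le r$. We call \emph{verticals} the components of the levels of $x$ in $S$.

\emph{Step 1: on some non-empty open set, the verticals are all complete in the same direction.} A non-zero ideal contains $\partial_y$, after exchanging $x$ and $y$ if necessary when $r=0$. So we may assume (P), and that the vertical of some point $s$ is incomplete.

The horizontal axis of the box of $z\in\tM$ is the graph of a polynomial $P_z$, over an interval of length proportional to $a(z)$. Its vertical axis has length proportional to $1/a(z)$. Thus $a\ge c$ on $\{s\}\times\R$, for some $c\in(0,1)$. Fix a compact disc $K$ around $s$, so small that the axes of all $z\in K\times\R$ with $a(z)\geq c$ pass over a common open interval. By (P), $|\log a|+\|P\|$ is proper on $K\times\R$.

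It suffices to find a path-connected subset of $K\times\R$ on which $a\ge c$ and $P$ is unbounded. Indeed, along such a set the point of abscissa $x$ of the lifted axis moves in a single vertical, at height $P_z(x)$. Take $\|P_{z_n}\|\to\infty$, and an interval on which a limit of $P_{z_n}/\|P_{z_n}\|$ does not vanish. The corresponding verticals are as required.

If $P$ is unbounded on $\{s\}\times\R$, we are done. Otherwise $a(s,t)\to\infty$ as $t\to\pm\infty$. Suppose that $P$ is unbounded on $K\times[0,\infty)$. For large $n$, choose $T_n$ such that, in $K\times[T_n,\infty)$, we have $a>1$ above $s$, and $a\neq1$ wherever $\|P\|\le n$. A path in this set, starting from $(s,T_n)$ and stopped when $\|P\|$ first equals $n$, has $a>1$ throughout. The union of these paths with $\{s\}\times\R$ is the desired set. Negative times are treated in the same way.

Finally, if $P$ were bounded on $K\times\R$, then $a\to+\infty$ uniformly on $K$ as $t\to\pm\infty$. Take a recurrent $s'$ interior to $K$, with $\gamma(s',t)$ close to $(s',0)$ for a large $t$. The coefficient $a$ of $\rho(\gamma)$ is then very small. So $a$ is very small at $\gamma(s',0)$, which lies above $K$ at a time close to $-t$. This is a contradiction.

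\emph{Step 2.} Let $O$ be a component of the interior of the union of the verticals complete in this direction. Two verticals of $O$ which are limits of the same verticals share their points of large height, because $S$ is Hausdorff. So the leaf space of $O$ is an interval, $O$ is contractible, and $D$ is injective on $O$.

The stabilizer $\Gamma_O$ acts properly on $O\times\R\subset N$. It is a discrete subgroup of the connected solvable group $G$, hence polycyclic \cite{Ra}. The quotient $\Gamma_O\backslash(O\times\R)$ is an aspherical open subset of $M$. If the Hirsch length of $\Gamma_O$ is three, this subset is compact and $\Gamma=\Gamma_O$.

Otherwise $O\neq S$, so (P) holds, and $\Gamma_O$ has a free abelian subgroup $A$ of finite index and rank at most two. For almost every $s\in O$, there are distinct $\gamma_n\in A$ with $\gamma_ns\to s$. Suppose that some $\gamma\in A$ acts non-trivially on $x$. For typical $s$ the points $\gamma^js$ have distinct abscissae, and $\gamma_n\gamma^js\to\gamma^js$. This forces $\rho(\gamma_n)\to1$, contrary to (P). So $A$ acts by maps $(x,y+q(x))$, and recurrence forces its rank to be two.

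The foliation of $M$ defined by $x$ then has an open set of compact leaves. The union of the compact leaves is closed \cite{Ha}, and an affine holonomy which is trivial on one side is trivial. So all leaves are compact, and they are the fibres of an analytic fibration over the circle. This contradicts Lemma \ref{lem:min}.
\end{proof}

\subsection{Identification of the flow}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Whenever $D$ is a diffeomorphism, $\tM=N$ and $\Gamma$ is a discrete subgroup of $G$.

\emph{Type {\rm(e)}.} By Lemma \ref{lem:min} the periods of $dx$ are dense. So $\Gamma$ is virtually nilpotent by Lemma \ref{lem:e}, and $G$ is nilpotent. It is simply connected, as are $B$ and $\exp\vv$. The Malcev hull of $\Gamma$ in $G$ has dimension three and acts properly on $N$, hence simply transitively. Since $X$ commutes with it, we are in case 2.

\emph{Type {\rm(d)}, or the Euclidean plane.} The group $\Gamma$ is polycyclic of Hirsch length three. It is not virtually nilpotent, by Lemma \ref{lem:min}. After a finite covering, $\Gamma=\Z^2\rtimes\Z$ with hyperbolic monodromy, and the holonomy of $\Z^2$ lies in the simply connected nilpotent group $[G,G]$. The logarithms $Z_1,Z_2$ of its generators commute and span a $\Gamma$-invariant subspace $\mathfrak a$.

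By Lemma \ref{lem:min}, $\g/\mathfrak a$ is nilpotent, so $\mathfrak a$ projects onto the translations of $\bb$. Thus $(Z_1,Z_2,X)$ is a commuting frame. The form vanishing on $\mathfrak a$ and equal to $1$ on $X$ is closed and descends to $M$. Since $b_1(M)=1$, it defines a fibration over the circle. The fibres are translation tori, the return time is constant, and the return map is affine and hyperbolic. We are in case 3.

\emph{Types {\rm(b)}, {\rm(c)}, or the hyperbolic plane.} Let $R$ be the radical of $G$. The quotient $G/R$ is respectively $\SLt$, $\SL$ or $\mathbf{PSL}(2,\R)$. By Auslander's theorem \cite[Theorem 8.24]{Ra}, the closure of the image of $\Gamma$ in $G/R$ has a solvable identity component. Its Lie algebra is an ideal by Lemma \ref{lem:min}, so this image is discrete.

We claim that $\Gamma\cap R$ is trivial. Outside type (c), this is because $\Gamma$ acts faithfully on $S$. In type (c), $\Gamma\cap R$ is finitely generated and embeds in the translations. If it were non-trivial it would have rank at least two, since $\Gamma$ fixes no direction. By \cite[Theorem 11.1]{He}, the image of $\Gamma$ in $G/R$ would be virtually cyclic, contrary to Lemma \ref{lem:min}.

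Thus $\Gamma$ embeds discretely in $G/R$. Its cohomological dimension is three, so the type is (b) and $\Gamma$ is a cocompact lattice of $\SLt$. A Levi factor gives $G=\vv\rtimes\SLt$ and identifies $N$ with one of the bundles $N_c$. By Lemma \ref{lem:eichler}, we are in case 4.
\end{proof}

\subsection{Smooth structures}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Add $X$ and $\mu$ to the structure. The flow has a dense orbit, so by Gromov's theorem \cite{Gr,Be} the structure is locally homogeneous on a dense open set $U$. More precisely, $U$ is the set of points where its jet of some large order lies in a given orbit of the jet group. By ergodicity, $U$ is connected and has full measure.

The transverse algebra of $U$ belongs to the list of paragraph \ref{ss:models}. In type (e), and in type (b) with $w=E$, a finite cover of $U$ carries an invariant non-vanishing section of $\mathrm TM/\R X$. By recurrence the Lyapunov exponents then vanish, which positive entropy excludes. In the other types, we saw in the proof of Proposition \ref{prop:homog} that a quadratic form in the functions $\omega(Y,Y')$ is a non-zero constant.

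If $U\ne M$, take a path of finite length in $U$ ending at a point $z\notin U$. By rigidity, the jets of the Killing fields along it solve a linear differential equation with bounded coefficients. So they converge, and by the previous remark their limits span $\mathrm T_zM$. The velocity of the path is therefore a combination of Killing fields with bounded coefficients. Lift the path to the frame bundle using these fields. The lift converges, and the jet of the structure is constant along it. Hence $z\in U$, a contradiction.

The structure is thus locally homogeneous on $M$, and analytic in the corresponding atlas. Theorem \ref{thm:main} applies. In its list, only the suspensions and the time changes of geodesic flows have positive entropy, and these are Anosov.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:twist}}

We remove the zeros of $X$ from $M_0$, and call \emph{leaves} the components of the fibres of $I$. Since they belong to a subanalytic family, their inner diameters are bounded by a constant $d$ \cite{Te}.

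\emph{Almost every leaf is compact.} A leaf of dimension one is an orbit which is closed in $M_0$. If it is recurrent, it is a circle. For leaves of dimension two, choose a Killing field $Y$ preserving $I$ and not collinear with $X$, with Hamiltonian $J$. By Sard's theorem, almost every leaf lifts to a component of a regular level of $J$, which is closed in $\tM$. The points of this component at distance at most $d$ from one of them form a compact set, which projects onto the leaf. So the leaf is compact, and is a torus.

A compact leaf has a tubular neighbourhood fibred by compact leaves. We show that, on such a tube, the generic orbit closures of $X$ are the orbits of an algebra $\tor$ spanned by periodic Killing fields defined on the whole tube.

\emph{Tubes of closed orbits.} If all orbits in the tube are closed, with an analytic period $T$, then the time-one map of $TX$ is the identity. So $TX$ is a Killing field, and we set $\tor=\R\,TX$. This covers leaves of dimension one.

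\emph{Tubes of tori.} The universal cover of the tube has coordinates $(r,y,t)$ with $(y,t)\in\R^2$, in which $r$ labels the leaves, $\omega=dr\wedge dy$ and $X=\partial_t$. Its deck group $A\simeq\Z^2$ translates $y$ by periods depending analytically on $r$. If their ratio is a rational constant, we are in the previous case. Otherwise it is irrational for a dense set of values of $r$.

The Killing fields preserving $r$ form a subalgebra $\g'$, and have the form $a(r)\partial_y+f(r,y)\partial_t$. Let $\n\subset\g'$ be the subalgebra on which $A$ acts unipotently. Since $A$ fixes the component $a$, the algebra $\n$ is transitive on the central leaf. If $f\partial_t\in\n$, then high iterated differences of $f$ under $A$ vanish. So $f$ is a polynomial in $y$ of bounded degree, first for irrational ratios and then for all $r$. Hence $\n$ is nilpotent. Its elements are complete, and $\exp\n$ is a simply connected group normalized by $A$.

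Fix a point of the central leaf. Consider the germs of automorphisms which fix it, preserve $r$, and commute on $\g'$ with the semisimple parts of the elements of $A$. By (G2) they form an algebraic group. Its Lie algebra lies in the sum of $\n$ and the centre of $\g'$. This centre lies in $\n$, since a central field $f\partial_t$ has $f$ independent of $y$. The algebraic group contains the isotropy of $A\cdot\exp\n$, so $A\cap\exp\n$ has finite index in $A$. The logarithms of its elements span a two-dimensional abelian algebra $\tor$ fixed by $A$. The group $\exp\tor$ acts properly, hence transitively on each leaf, as required.

In both cases $\tor$ is determined by $X$ on any invariant open part of the tube. It is spanned by the periodic fields which commute with $X$ and are tangent to its orbit closures.

\emph{Continuation.} Fix one tube. Extend its algebra $\tor$ to $\tM$ by (G1), and choose a lattice $\Lambda\subset\tor$ such that $\exp Z$ agrees with an element $\gamma_Z\in\Gamma$ above the tube, for all $Z\in\Lambda$. Consider the points where $\tor$ is complete and these equalities hold. Let $\Omega$ be the component of the interior of this set which contains the lifted tube. By analytic continuation, the $\tor$-orbits of a dense set of points of $\Omega$ project onto orbit closures of $X$.

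Let $z\in\overline\Omega$ be the limit of points $z_n\in\Omega$ lying above tubes as before. By uniqueness, $\tor$ is the algebra of the tube of $z_n$. So each $Z\in\tor$ is single-valued on the leaf of $z_n$, where \eqref{eq:norm} bounds its norm by $e^{Cd}\|Z\|_{z_n}$. The trajectories of $Z$ through the $z_n$ thus have uniformly bounded speed, and the trajectory through $z$ is complete. For $Z$ in a basis of $\Lambda$, the map $\exp Z$ is then defined near $z$, and equals $\gamma_Z$ there by analyticity. Hence $z\in\Omega$.

So $\Omega=\tM$. By uniqueness again, $\Gamma$ normalizes $\tor$, and $X$ generates a twist flow. \qed

\end{document}
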